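\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Formal and smooth CR maps]{Formal and smooth CR maps\\ near orbits of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\M{\mathcal M}
\def\O{\mathcal O}
\def\X{\mathcal X}
\def\S{\mathcal S}
\def\D{\mathcal D}
\def\m{\mathfrak m}
\def\d{\partial}
\def\J{\operatorname{Jac}}
\def\Re{\operatorname{Re}}

\begin{document}

\begin{abstract}
Let $(M,p)$ be a germ of a real-analytic generic submanifold of $\C^N$, of arbitrary codimension, whose CR orbit at $p$ has codimension at most one in $M$. We prove that every formal map sending $M$ into a real-analytic subset of $\C^{N'}$ is approximated, to any order, by smooth CR maps into that set. No nondegeneracy is assumed. In particular, the formal and the smooth CR classifications of such germs coincide. The bound on the orbit is sharp: we construct two generic submanifolds of $\C^4$, with orbits of codimension two and minimal elsewhere, that are formally equivalent but not CR diffeomorphic.
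\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the passage from formal to actual mappings between real-analytic sets in complex space. A formal holomorphic map $H:(\C^N,p)\to(\C^{N'},p')$ is a vector of power series in $Z-p$ with constant term $p'$. Given a real-analytic generic submanifold $M\subset\C^N$, we denote by $c(M,p)$ the codimension in $M$ of the local CR orbit of $p$. Thus $M$ is minimal at $p$ exactly when $c(M,p)=0$.

Most of what is known about formal maps assumes minimality. After the work of Chern and Moser \cite{CM} and of Baouendi, Ebenfelt and Rothschild \cite{BER00}, Baouendi, Mir and Rothschild \cite{BMR} proved convergence and approximation theorems for finite maps. Suny\'e \cite{Su} proved that a formal map with nonzero Jacobian from a minimal manifold into a holomorphically nondegenerate one of the same dimension converges. For targets of any dimension, Meylan, Mir and Zaitsev \cite{MMZ} obtained approximation by convergent maps when the target is real-algebraic. Lamel and Mir \cite{LM17,LM18} proved convergence when the target contains no complex curve.

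The situation changes as soon as $c(M,p)=1$. Kossovskiy and Shafikov \cite{KS} found hypersurfaces in $\C^2$ that are formally but not biholomorphically equivalent. Kossovskiy, Lamel and Stolovitch \cite{KLS} then showed that formally equivalent hypersurfaces in $\C^2$ are nevertheless $C^\infty$ CR equivalent. This suggests that Artin's approximation theorem \cite{Ar} should survive at nonminimal points if holomorphic maps are replaced by smooth CR maps. We determine the exact bound on $c(M,p)$ under which this is always true.

\begin{Thm}\label{t:main}
Let $(M,p)$ be a germ of a real-analytic generic submanifold of $\C^N$, of any codimension, with $c(M,p)\le1$. Let $(M',p')$ be a germ of a real-analytic subset of $\C^{N'}$, and let $H:(\C^N,p)\to(\C^{N'},p')$ be a formal holomorphic map sending $M$ into $M'$. For every positive integer $k$ there is a germ of a $C^\infty$ CR map $h^k:(M,p)\to(M',p')$ whose Taylor series at $p$ agrees with $H$ up to order $k$.

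If $c(M,p)=1$, the map $h^k$ is real-analytic off the orbit of $p$. If $c(M,p)=0$, it is real-analytic.
\end{Thm}

Our concern is the case $c(M,p)=1$; the minimal case is obtained from it by a restriction. Applied to invertible maps, the theorem gives the following.

\begin{Cor}\label{c:equiv}
Let $(M,p)$ and $(M',p')$ be germs of real-analytic generic submanifolds of $\C^N$ of the same codimension, with $c(M,p)\le1$. They are formally equivalent if and only if they are $C^\infty$ CR equivalent.
\end{Cor}

In arbitrary codimension, Baouendi, Rothschild and Zaitsev \cite{BRZ} proved such a statement, with biholomorphic equivalence, for $p$ outside a proper real-analytic subset of $M$. Under the nondegeneracy assumptions of \cite{Su} the formal map itself is realized.

\begin{Thm}\label{t:exact}
In the situation of Theorem {\rm\ref{t:main}}, assume that $M'$ is a holomorphically nondegenerate generic submanifold of $\C^N$ of the same codimension as $M$, and that $\J H\not\equiv0$. Then $H$ is the Taylor series of a germ of a $C^\infty$ CR map $(M,p)\to(M',p')$.
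\end{Thm}

All three statements fail for orbits of codimension two.

\begin{Thm}\label{t:example}
There are real-analytic generic submanifolds $M_0,M_1\subset\C^4$ of codimension two, with $c(M_0,0)=c(M_1,0)=2$, that are minimal and Levi nondegenerate off the orbit of $0$, and such that $(M_0,0)$ and $(M_1,0)$ are formally equivalent but not $C^\infty$ CR equivalent.
\end{Thm}

We do not attempt to decide which individual germs with $c(M,p)\ge2$ have the approximation property.

The main step is Theorem \ref{t:structure}. It says that, in any codimension, the divergence of $H$ comes from free parameters and from finitely many power series in a single variable. Its proof follows the scheme of \cite{Mir,Ju,Su}, in which convergence of all transversal derivatives is propagated along Segre sets by means of Artin approximation. In our setting $H$ need not converge along any Segre set, so we propagate two ideals that determine each other. These are in the spirit of Milman's work \cite{Mil} and of the reflection ideals of \cite{BMR}. The one-variable series then satisfy an infinite system of ordinary differential equations, which we solve on sectors. The use of singular differential equations at nonminimal points goes back to \cite{KS,KLS}.

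Section \ref{s:prelim} contains the notation and the algebraic tools. Theorem \ref{t:structure} is proved in Section \ref{s:structure}, and the differential equations are treated in Section \ref{s:ode}. Theorem \ref{t:main} and its consequences are proved in Section \ref{s:proofs}, and Theorem \ref{t:example} in Section \ref{s:example}.

\section{Preliminaries}\label{s:prelim}

We take $p=0$ and $p'=0$. A bar over a power series conjugates its coefficients, and $\m$ denotes the maximal ideal of the local ring at hand.

\subsection{Segre chains}
Let $M$ have codimension $d$, and put $n=N-d$. Its complexification $\M\subset\C^N_Z\times\C^N_\zeta$ is invariant under $(Z,\zeta)\mapsto(\bar\zeta,\bar Z)$. In suitable coordinates $Z=(z,z^*)$, $\zeta=(\chi,\chi^*)$ in $\C^n\times\C^d$, it is given by $z^*=Q(z,\zeta)$, or equivalently by $\chi^*=\bar Q(\chi,Z)$. So both $(Z,\chi)$ and $(z,\zeta)$ are coordinates on $\M$. Let $\pi_1,\pi_2$ be the projections of $\M$ to the two factors.

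Let $\rho(Z',\bar Z')$ be a vector of real-valued generators of the ideal of $(M',0)$. The formal map $H$ \emph{sends $M$ into $M'$} if $\rho(H(Z),\bar H(\zeta))=0$ as a formal power series on $\M$. The Taylor series of a smooth CR map is the restriction to $M$ of a unique formal holomorphic map \cite[\S1.7]{BER}, and we identify the two.

For small $\nu\in\C^n$ define local biholomorphisms of $\M$ by
\[
A_\nu(Z,\chi)=(Z,\chi+\nu),\qquad B_\nu(z,\zeta)=(z+\nu,\zeta).
\]
Then $A_\nu$ preserves $\pi_1$ and $B_\nu$ preserves $\pi_2$. For $s=(s_1,\dots,s_{2j})$ put $\Gamma_s=B_{s_{2j}}A_{s_{2j-1}}\cdots B_{s_2}A_{s_1}$. The complexification $\O\subset\M$ of the local CR orbit of $0$ is a complex submanifold of codimension $c(M,0)$, invariant under all $A_\nu$ and $B_\nu$. By the Segre set theorem \cite[\S10.5]{BER}, for large $j$ the map $s\mapsto\Gamma_s(0)\in\O$ has generic rank $\dim\O$.

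Assume now that $c(M,0)=1$. By invariance,
\begin{equation}\label{e:orbit}
\O=\pi_1^{-1}(W)=\pi_2^{-1}(\bar W)
\end{equation}
for a smooth complex hypersurface $W\subset\C^N$, and $M\cap W$ is the orbit of $0$. Fix a real-analytic arc $\gamma:(\R,0)\to(M,0)$ transversal to the orbit. Its complexification is transversal to $W$. Put $\mu_0(t)=(\gamma(t),\bar\gamma(t))\in\M$.

A \emph{chain} is a holomorphic germ $\mu(s,t)$ with values in $\M$, obtained from $\mu_0$ by finitely many operations $\mu\mapsto A_{\pm\nu}\mu$ or $\mu\mapsto B_{\pm\nu}\mu$. Each operation adds a new variable $\nu$ to $s$.

\begin{Lem}\label{l:loop}
There are a chain $\mu=(a,b)$ and a linear map $\lambda\mapsto s^0(\lambda)$, $\lambda\in\C$, such that $\mu(s^0(\lambda),t)=\mu_0(t)$, and such that $s\mapsto a(s,0)\in W$ has rank $N-1$ at $s^0(\lambda)$ for all small $\lambda\ne0$.
\end{Lem}

\begin{proof}
Choose $j$ and $s^*$ so that $s\mapsto\Gamma_s(0)$ has rank $\dim\O$ at $\lambda s^*$ for small $\lambda\neq0$. Take $\mu((s,s'),t)=\Gamma_{s'}^{-1}\Gamma_s\,\mu_0(t)$ and $s^0(\lambda)=(\lambda s^*,\lambda s^*)$.
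\end{proof}

\subsection{Convergent series with formal parameters}
Let $V=\C[[t]]$, where $t$ is a single variable. For a finite set of variables $x$, let $V\{x\}\subset\C[[t,x]]$ be the ring of all series
\[
\Psi(x,y(t)),\qquad \Psi\in\C\{x,Y\},\quad y\in(t\C[[t]])^r,\quad r\ge0.
\]
It contains $V$ and $\C\{t,x\}$. Such series occur in the work of Denef and Lipshitz \cite{DL}. We use the rings $V\{x\}[[\eta]]$, where $\eta$ is another finite set of variables. They are stable under conjugation and under partial derivatives. Taylor's formula in $\eta$ shows that they are also stable under substitution of elements of the maximal ideal for the variables $x$.

The implicit function theorem holds in these rings. Namely, if $g\in V\{x,Y\}[[\eta]]^q$, $g(0)=0$ and $\d_Yg(0)$ is invertible, then the formal solution $Y$ of $g=0$ lies in $V\{x\}[[\eta]]^q$. Indeed, at $\eta=0$ this is the holomorphic implicit function theorem, and the other coefficients are found recursively. In particular these rings are Henselian.

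\begin{Lem}\label{l:excellent}
The ring $V\{x\}[[\eta]]$ is an excellent regular local ring with completion $\C[[t,x,\eta]]$.
\end{Lem}

\begin{proof}
We first show that $V\{x\}$ is Noetherian, by induction on the number of variables $x$. If $f=\Psi(x,y(t))$ vanishes at $t=0$, then $\Psi=\sum Y_i\Psi_i$, so $f/t=\sum(y_i/t)\Psi_i(x,y(t))$ is in $V\{x\}$. Hence every nonzero ideal has the form $t^kJ$, where the ideal $J$ contains some $f=\Psi(x,y(t))$ with $\Psi(x,0)\not\equiv0$. After a linear change of $x=(x',x_m)$, Weierstrass division by $\Psi$ shows that $V\{x\}/(f)$ is a finite $V\{x'\}$-module. So $J$ is finitely generated.

Thus $R=V\{x\}[[\eta]]$ is Noetherian and local, with maximal ideal $(t,x,\eta)$. The quotient $R/\m^k$ has the monomials of degree less than $k$ as a basis. So the completion of $R$ is $\C[[t,x,\eta]]$, and $R$ is regular. Finally, a regular local $\C$-algebra with residue field $\C$ is excellent if it has $\C$-derivations dual to a regular system of parameters \cite[Theorem 102]{Mat}.
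\end{proof}

The next result is the analogue of P\l oski's theorem \cite{Pl}. We derive it from Popescu's theorem \cite{Po}, which states that a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones.

\begin{Pro}\label{p:ploski}
Let $f$ be a finite system in $V\{x,Y\}[[\eta]]$, and let $\hat h\in\C[[t,x,\eta]]^q$ satisfy $\hat h(0)=0$ and $f(\hat h)=0$. There are variables $u$, a map $\Phi\in V\{x,u\}[[\eta]]^q$ and formal series $\hat u(t,x,\eta)$, both vanishing at $0$, such that $f(\Phi)=0$ and $\Phi|_{u=\hat u}=\hat h$. In particular, $\hat h$ is approximated to any order by solutions in $V\{x\}[[\eta]]^q$.
\end{Pro}

\begin{proof}
Let $R=V\{x,Y\}[[\eta]]$. The polynomial system $f_i=\sum_jc_{ij}g_j$, in the unknowns $c_{ij},g_j$, has a solution in $\widehat R$ with $g=Y-\hat h$. By Lemma \ref{l:excellent} and Popescu's theorem, this solution factors through a smooth $R$-algebra $S$.

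Let $\mathfrak n\subset S$ be the preimage of the maximal ideal of $\widehat R$. Its residue field is $\C$, and there are elements $u=(u_1,\dots,u_e)$ of $\mathfrak n$ such that $S$ is \'etale over $R[u]$ at $\mathfrak n$. Since $R'=V\{x,Y,u\}[[\eta]]$ is Henselian, the inclusion $R[u]\subset R'$ extends to a local homomorphism $S_{\mathfrak n}\to R'$. Let $\tilde u(t,x,\eta,Y)$ be the image of $u$ in $\widehat R$. By uniqueness of lifts along \'etale maps, $S_{\mathfrak n}\to\widehat R$ is the composite of $S_{\mathfrak n}\to R'$ with the substitution $u=\tilde u$. We obtain $c_{ij},g_j\in R'$ with
\[
f_i=\sum_jc_{ij}g_j,\qquad g|_{u=\tilde u}=Y-\hat h .
\]

After adding to $u$ a linear function of $Y$, we may assume $\d_Y\tilde u(0)=0$. Then $\d_Yg(0)$ is the identity. Let $Y=\Phi$ be the solution of $g=0$. Then $f(\Phi)=0$, and uniqueness in the implicit function theorem gives $\Phi|_{u=\hat u}=\hat h$ for $\hat u=\tilde u|_{Y=\hat h}$. The last assertion follows by truncating $\hat u$.
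\end{proof}

\section{Reduction to power series in one variable}\label{s:structure}

Throughout this section $c(M,0)=1$, and $H$ sends $M$ into $M'$.

\begin{Thm}\label{t:structure}
There are holomorphic coordinates $Z=(x,w)\in\C^{N-1}\times\C$, in which $W=\{w=0\}$ and $\gamma(t)=(0,t)$, with the following property. There are a convergent map $\Psi(x,u,Y)$ and formal series $\hat u\in\C[[Z]]^e$ and $y\in\R[[t]]^r$, all vanishing at $0$, such that
\begin{equation}\label{e:param}
H(Z)=\Psi\big(x,\hat u(Z),y(w)\big)
\end{equation}
and, writing $\zeta=(\tilde x,\tau)$,
\begin{equation}\label{e:identity}
\rho\big(\Psi(x,u,y(w)),\bar\Psi(\tilde x,v,y(\tau))\big)=0\quad\text{on }\M,
\end{equation}
where $u$ and $v$ are independent variables.
\end{Thm}

\subsection{A pair of ideals}
A \emph{family} is a formal map $F(Z,\sigma)$ with values in $\C^{N'}$ and $F(0,0)=0$, where $\sigma$ is any finite set of parameters. It \emph{solves} an ideal $I\subset\C[[Z,Z']]$ if $f(Z,F)=0$ for all $f\in I$. For two families write $F\perp G$ if
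\[
\rho\big(F(Z,\sigma),\bar G(\zeta,\sigma')\big)=0\quad\text{on }\M,
\]
with $\sigma$ and $\sigma'$ independent. This relation is symmetric because $M$ and $\rho$ are real. By assumption $H\perp H$.

Given a family $G$, write $\rho(Z',\bar G(\zeta,\sigma))$ in the coordinates $(Z,\chi)$ of $\M$ and expand it in powers of $(\chi,\sigma)$. Let $\mathfrak c(G)\subset\C[[Z,Z']]$ be the ideal generated by the components of the coefficients. Then $F\perp G$ if and only if $F$ solves $\mathfrak c(G)$.

For a set $\X$ of families, let $\X^\perp$ be the set of all $F$ with $F\perp G$ for every $G\in\X$. Put
\[
\X_1=\{H\}^\perp,\qquad \X_2=\X_1^\perp .
\]
By symmetry $H\in\X_2$ and $\X_2^\perp=\X_1$. Since $H\in\X_1$, we also have $\X_2\subset\X_1$. Hence
\begin{equation}\label{e:selforth}
F\perp F\quad\text{for all }F\in\X_2 .
\end{equation}
For $\{i,j\}=\{1,2\}$ put $I_i=\sum_{G\in\X_j}\mathfrak c(G)$. The families that solve $I_i$ are exactly the elements of $\X_i$. We regard the conjugate ideals $\bar I_i$ as ideals of $\C[[\zeta,\zeta']]$.

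\subsection{A propagation lemma}
Let $a(s,t)$ be a holomorphic germ with values in $\C^N$ and $a(0)=0$. For an ideal $I\subset\C[[Z,Z']]$, let $a^\sharp I\subset\C[[t,s,\eta,Z']]$ be the ideal generated by the series $f(a(s,t)+\eta,Z')$, $f\in I$. Here $\eta\in\C^N$. We say that $I$ is \emph{tame along $a$} if $a^\sharp I$ is generated by elements of $V\{s,Z'\}[[\eta]]$. This property persists if we add to $s$ variables on which $a$ does not depend.

\begin{Lem}\label{l:propagate}
Let $\mu(s,t)=(a,b)$ be a holomorphic germ with values in $(\M,0)$, and let $\{i,j\}=\{1,2\}$. Assume either that $\bar I_j$ is tame along $b$, or that there are no variables $s$. Then $I_i$ is tame along $a$.
\end{Lem}

\begin{proof}
Choose $G_1,\dots,G_l\in\X_j$ with $I_i=\sum\mathfrak c(G_\nu)$. We may assume that they have the same parameters $\sigma$. Let $b_\chi$ be the $\chi$-component of $b$. Treating $s,t$ as additional variables, we change coordinates on $\M$ by
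\[
Z=a(s,t)+\eta,\qquad \chi=b_\chi(s,t)+\xi .
\]
Then $\zeta=b+\beta$, where $\beta(t,s,\eta,\xi)$ is holomorphic and vanishes for $\eta=\xi=0$. For a formal map $K(t,s,\eta,\sigma)$ with $K(0)=0$, put
\[
E(K)=\rho\big(Z',K(t,s,\beta,\sigma)\big).
\]
By the \emph{coefficients} of $E(K)$ we mean the components of its coefficients with respect to $(\xi,\sigma)$. They lie in the ring $R=\C[[t,s,\eta,Z']]=\C[[t,s,Z,Z']]$. Put $K_\nu=\bar G_\nu(b+\eta,\sigma)$. We make three observations.

(1) \emph{The coefficients of the $E(K_\nu)$ generate $a^\sharp I_i$.} They generate the smallest ideal of $R$ whose extension to $R[[\xi,\sigma]]=R[[\chi,\sigma]]$ contains the components of all $E(K_\nu)$. Since $E(K_\nu)=\rho(Z',\bar G_\nu(\zeta,\sigma))$, expansion in $(\chi,\sigma)$ shows that this ideal is $I_iR=a^\sharp I_i$.

(2) \emph{If $K$ solves $b^\sharp\bar I_j$, the coefficients of $E(K)$ belong to $a^\sharp I_i$.} The series $K(t,s,\zeta-b(s,t),\sigma)$ solves $\bar I_j$. It is therefore the conjugate of a family $G\in\X_j$ with parameters $(t,s,\sigma)$. Now $E(K)=\rho(Z',\bar G)$ and $\mathfrak c(G)\subset I_i$, so the components of $E(K)$ lie in $I_iR[[\chi,\sigma]]$.

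(3) \emph{If $K$ has components in $V\{s\}[[\eta,\sigma]]$, the coefficients of $E(K)$ belong to $V\{s,Z'\}[[\eta]]$.} This holds because $\rho$ and $\beta$ converge and $\beta\in(\eta,\xi)$.

If there are no variables $s$, then (3) applies to the $K_\nu$ themselves, and (1) finishes the proof.

Assume next that $\bar I_j$ is tame along $b$. By (1), finitely many coefficients $e_1,\dots,e_m$ of the $E(K_\nu)$ generate $a^\sharp I_i$. Each $K_\nu$ solves $b^\sharp\bar I_j$. By Proposition \ref{p:ploski}, it is approximated to any order by a solution $K_\nu^*$ with components in $V\{s\}[[\eta,\sigma]]$. Let $e_1^*,\dots,e_m^*$ be the corresponding coefficients of the $E(K^*_\nu)$. By (2) and (3) they lie in $a^\sharp I_i$ and in $V\{s,Z'\}[[\eta]]$. If the order of approximation is high enough, the Artin--Rees lemma gives $e^*_\kappa-e_\kappa\in\m\cdot a^\sharp I_i$ for all $\kappa$. By Nakayama's lemma the $e_\kappa^*$ generate $a^\sharp I_i$.
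\end{proof}

\begin{Cor}\label{c:tame}
For every chain $\mu=(a,b)$, the ideals $I_1,I_2$ are tame along $a$, and $\bar I_1,\bar I_2$ are tame along $b$.
\end{Cor}

\begin{proof}
Lemma \ref{l:propagate}, applied to $(\bar b,\bar a)$, gives the same statement with the two sides exchanged. The corollary therefore holds for $\mu_0$. Each operation in the definition of a chain leaves one of the components $a,b$ unchanged, and the lemma then gives tameness along the other.
\end{proof}

\subsection{Proof of Theorem \ref{t:structure}}
Take the chain of Lemma \ref{l:loop}, and let $g_1,\dots,g_m$ generate $I_2$. Setting $\eta=0$ in Corollary \ref{c:tame}, we find $f_1,\dots,f_l\in V\{s,Z'\}$ that generate the same ideal of $\C[[t,s,Z']]$ as the series $g_j(a(s,t),Z')$.

Substitute $s=s^0(\lambda)+s'$. Both systems then become power series in $(t,s',Z')$ whose coefficients are holomorphic in $\lambda$ on a common disc $\Delta$ about $0$. For the $f_i$ this follows from the definition of $V\{s,Z'\}$. For the $g_j$ it follows from $a(s^0(\lambda),0)=0$.

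We claim that the two systems generate the same ideal of $\C[[t,s',Z']]$ for every fixed $\lambda\in\Delta$ outside a countable set. Fix $k$. Multiply each system by all monomials in $(t,s',Z')$ and reduce modulo $(t,s',Z')^k$. This gives two finite matrices holomorphic on $\Delta$, whose columns span the same $\C[[\lambda]]$-module. So each has the same generic rank as the matrix obtained by juxtaposing them. Their columns therefore span the same vector space for $\lambda$ outside a discrete subset of $\Delta$. Letting $k$ vary, we obtain the claim from Krull's intersection theorem.

Fix a small $\lambda_0\ne0$ outside this countable set. By Lemma \ref{l:loop} there is a linear map $L$ such that $x\mapsto a(s^0(\lambda_0)+Lx,0)$ is a local biholomorphism from $(\C^{N-1},0)$ onto $(W,0)$. The map
\[
(x,w)\mapsto a(s^0(\lambda_0)+Lx,w)
\]
sends $(0,w)$ to $\gamma(w)$, and $\gamma$ is transversal to $W$. So $(x,w)$ are coordinates on $(\C^N,0)$ of the required kind. In these coordinates, with $t=w$, the ideal $I_2$ is generated by the $f_i$ evaluated at $s=s^0(\lambda_0)+Lx$. These series belong to $V\{x,Z'\}$.

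Since $H$ solves $I_2$, Proposition \ref{p:ploski} provides $\Phi\in V\{x,u\}^{N'}$ solving $I_2$, and $\hat u$ with $\Phi|_{u=\hat u}=H$. Then $\Phi\in\X_2$, so $\Phi\perp\Phi$ by \eqref{e:selforth}. Write $\Phi=\Psi(x,u,y(w))$. By separating real and imaginary parts we may assume that $y$ has real coefficients. This gives \eqref{e:param} and \eqref{e:identity}. \qed

\section{Real sectorial solutions}\label{s:ode}

Let $S_\varepsilon=\{0<|t|<\varepsilon,\ |\arg t|<\varepsilon\}$. Let $\S$ be the ring of germs, as $\varepsilon\to0$, of holomorphic functions on $S_\varepsilon$ that are real on the real axis and have an asymptotic expansion in $\R((t))$. The expansion map $\S\to\R((t))$ commutes with $d/dt$, and it is onto by the Borel--Ritt theorem. An element of $\S$ with nonzero expansion is a unit.

For $Y\in\R^r$ put $\D_k=\R\{t,Y\}[Y^{(1)},\dots,Y^{(k)}]$ and $\D=\bigcup_k\D_k$.

\begin{Pro}\label{p:ode}
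For every $y\in(t\R[[t]])^r$ there is $Y\in\S^r$, with expansion $y$, such that
\[
R(t,y,y',\dots)=0\ \Longrightarrow\ R(t,Y,Y',\dots)=0\qquad\text{for all }R\in\D .
\]
\end{Pro}

We begin with a determined system. Without the reality condition, results of this type are classical (see \cite{Wa,RS}). Reality is essential here, so we give a proof.

\begin{Lem}\label{l:sector}
Let $P\in\R\{t,C,U\}^m$ and $P_0\in\R\{t,C,U\}$, with $C\in\R^m$. Let $\hat c,\hat u$ have components in $t\R[[t]]$ and satisfy
\[
P_0(t,\hat c,\hat u)\ne0,\qquad \hat c\,'=(P/P_0)(t,\hat c,\hat u).
\]
Given $U$ with components in $\S$ and expansion $\hat u$, there is $C\in\S^m$ with expansion $\hat c$ such that $C'=(P/P_0)(t,C,U)$.
\end{Lem}

\begin{proof}
Choose $C^0\in\S^m$ with expansion $\hat c$, and put $C=C^0+\varphi$. The equation becomes
\begin{equation}\label{e:phi}
\varphi'=B\varphi+e+\mathcal N(\cdot,\varphi).
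\end{equation}
Here $B$ has entries in $\S$, the term $e$ is flat, and $\mathcal N$ vanishes to second order at $\varphi=0$. All three are real for real arguments.

We use the Hukuhara--Turrittin theorem \cite[Theorem 19.1]{Wa}. It provides an integer $\nu\geq1$ such that, in the variable $x=t^{-1/\nu}$ and on a narrow sector about the positive axis, $\varphi'=B\varphi$ has a fundamental matrix $\Pi(x)e^{\Lambda(x)}$. The matrix $\Lambda$ is diagonal with polynomial entries, and $\Pi,\Pi^{-1}$ have polynomial growth. We write \eqref{e:phi} in the variable $x$, keeping the same notation. Since $P_0(t,C^0,U)$ is bounded below by a power of $|t|$, there is an integer $p$ such that, for large $|x|$,
\begin{equation}\label{e:N}
|\mathcal N(x,\varphi)-\mathcal N(x,\psi)|\le|x|^p\max(|\varphi|,|\psi|)\,|\varphi-\psi|
\quad\text{if }|\varphi|,|\psi|\le|x|^{-p}.
\end{equation}
Let $\Omega=\{R+re^{i\vartheta}:r\ge0,\ |\vartheta|\le\theta\}$, with $\theta>0$ small and fixed and $R$ large. For functions continuous on $\Omega$ and holomorphic inside, put $\|g\|_\kappa=\sup_\Omega|x|^\kappa|g|$.

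Let $q$ be a diagonal entry of $\Lambda$. We may assume that $q=0$ or that $q$ has leading term $\alpha x^\delta$ with $\delta\geq1$. We solve $\varphi'-q'\varphi=g$ by
\[
T_qg(x)=\int^x e^{q(x)-q(s)}g(s)\,ds,
\]
with the following paths of integration.
\begin{itemize}
\item If $q=0$ or $\Re\alpha>0$, we integrate from $+\infty$ along the horizontal ray. On it $\Re q(s)\ge\Re q(x)$.
\item If $\Re\alpha<0$, we integrate along the segment from $R$ to $x$. On it $|e^{q(x)-q(s)}|\le e^{-c|x-s|}$ with $c>0$ independent of $R$, and $|x|\le|s|(1+|x-s|)$.
\item If $\alpha=-i|\alpha|$, we use, in reverse, the path that rises vertically from $x$ to the upper edge of $\Omega$ and follows this edge to infinity. The function $\Re q$ increases on the vertical part. It increases on the edge as well, where $\Re(q'(s)e^{i\theta})$ has the sign of $\sin((\delta-1)\arg s+\theta)+O(1/R)>0$. The case $\alpha=i|\alpha|$ is symmetric.
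\end{itemize}
In each case $\|T_qg\|_{\kappa-1}\le c_\kappa\|g\|_\kappa$ for $\kappa\geq2$, with $c_\kappa$ independent of $R$.

Applying these operators to the components of $\Pi^{-1}g$ and multiplying by $\Pi$, we obtain a right inverse $T$ of $d/dx-B$. After increasing $p$ and the constants,
\[
\|Tg\|_{\kappa-p}\le c_\kappa\|g\|_\kappa\qquad(\kappa\ge p).
\]
Put $g^*(x)=\overline{g(\bar x)}$. Since $B^*=B$, we may replace $Tg$ by $\frac12\big(Tg+(T(g^*))^*\big)$. Then $T$ preserves the condition $g^*=g$.

Take $\kappa=2p+1$. By \eqref{e:N}, the map $\varphi\mapsto T(e+\mathcal N(\cdot,\varphi))$ has Lipschitz constant $O(1/R)$ on $\{\varphi=\varphi^*,\ \|\varphi\|_\kappa\le1\}$. Also $\|Te\|_\kappa\to0$ as $R\to\infty$. So for large $R$ the map has a fixed point $\varphi$, which solves \eqref{e:phi}. If $\|\varphi\|_{\kappa'}<\infty$ with $\kappa'>2p$, the fixed point equation gives $\|\varphi\|_{2\kappa'-2p}<\infty$. Hence $\varphi$ is flat. Finally, $\Omega$ contains the image of some $S_\varepsilon$.
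\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{p:ode}}]
Let $F_k\subset\R((t))$ be the field generated by the values at $y$ of the elements of $\D_k$, and let $F=\bigcup F_k$. Differentiation maps $F_k$ into $F_{k+1}$. We shall construct a homomorphism $F\to\S$ that commutes with $d/dt$.

\emph{Step 1: the field $F$.} Suppose that $(y_j^{(k)})_{j\in J_k}$ is a transcendence basis of $F_k$ over $F_{k-1}$. Differentiating the minimal equations of the other $y_i^{(k)}$ shows that $F_{k+1}=F_k(y_j^{(k+1)}:j\in J_k)$. So we can choose $J_{k+1}\subset J_k$, and these sets are eventually equal to a fixed set $J$. Fix a large $k$ and put $u=(y_j^{(k+1)})_{j\in J}$. Then
\[
F_{k+1}=F_k(u),\qquad F=F_k(u,u',u'',\dots),
\]
and the components of $u,u',\dots$ are algebraically independent over $F_k$.

\emph{Step 2: the relations of order at most $k$.} Let $\xi$ be the vector $(y,y',\dots,y^{(k)})$ minus its value at $0$. After a translation, $\D_k$ is a subring of $\R\{t,\Xi\}$, and evaluation at $y$ is the substitution $\Xi=\xi$. Let $\mathfrak p\subset\D_k$ be its kernel.

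Choose $f=(f_1,\dots,f_q)$ in $\mathfrak p$ such that $\d_\Xi f(t,\xi)$ has rank $q$ over $\R((t))$, with $q$ maximal. Split $\Xi=(\Xi^a,\Xi^b)$ so that $\delta=\det\d_{\Xi^a}f$ satisfies $\delta(t,\xi)\ne0$, and let $\kappa$ be the order of this series. Let $\xi_0$ be the Taylor polynomial of $\xi$ of degree $2\kappa$, and let $J^*$ be the adjugate of $\d_{\Xi^a}f(t,\xi_0)$. The series
\[
t^{-2\kappa}J^*f\big(t,\xi_0^a+t^\kappa D,\ \xi_0^b+t^{2\kappa}C\big)
\]
is convergent in $(t,D,C)$ and vanishes at $0$. Its derivative in $D$ at $0$ is a nonzero multiple of the identity. Solving for $D$, we obtain a real convergent map
\[
\Theta(t,C)=\big(\xi_0^a+t^\kappa D(t,C),\ \xi_0^b+t^{2\kappa}C\big)
\]
with $f(t,\Theta)=0$ and $\Theta(t,\hat c)=\xi$, where $\hat c=t^{-2\kappa}(\xi^b-\xi_0^b)$.

We claim that $g(t,\Theta)=0$ for all $g\in\mathfrak p$. Let $X_jg\in\D_k$ be the Jacobian determinant of $(f,g)$ with respect to $(\Xi^a,\Xi^b_j)$. By the maximality of $q$, $X_jg\in\mathfrak p$. Since $f(t,\Theta)=0$, we have
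\[
\delta(t,\Theta)\,\d_{C_j}\big(g(t,\Theta)\big)=t^{2\kappa}(X_jg)(t,\Theta).
\]
By induction on the order, simultaneously for all $g\in\mathfrak p$, every $C$-derivative of $g(t,\Theta)$ vanishes at $C=\hat c$. The claim follows.

\emph{Step 3: the homomorphism.} By Step 1, $(\xi^b)'=(A/A_0)(t,\xi,u)$, where $A_0$ and the components of $A$ are polynomials in $u$ with coefficients in $\D_k$, and $A_0(t,\xi,u)\ne0$. Choose $U$ with components in $\S$ and expansion $u$. The equation
\begin{equation}\label{e:C}
(\xi_0^b+t^{2\kappa}C)'=(A/A_0)(t,\Theta(t,C),U)
\end{equation}
is of the form treated in Lemma \ref{l:sector}, with $U-u(0)$ in place of $U$. Let $C$ be a solution with expansion $\hat c$.

By Step 2, the substitution $\Xi=\Theta(t,C(t))$ maps $\mathfrak p$ to zero. It maps the other elements of $\D_k$ to units of $\S$, so it defines a homomorphism $\phi:F_k\to\S$. Extend $\phi$ to $F$ by $\phi(u^{(i)})=U^{(i)}$. This is possible by Step 1, and $\phi(g)$ has expansion $g$ for every $g\in F$.

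The map $\nabla g=\phi(g)'-\phi(g')$ is a derivation from $F$ to $\S$. By the chain rule,
\[
\nabla\big(g(t,\xi)\big)=\phi\big(\d_\Xi g(t,\xi)\big)\cdot\nabla\xi\qquad(g\in\D_k).
\]
We have $\nabla u^{(i)}=0$ by construction, and $\nabla\xi^b=0$ by \eqref{e:C}. Taking $g=f$ gives $\nabla\xi^a=0$. Hence $\nabla=0$. For $Y=\phi(y)$ and $R\in\D$ we conclude that $R(t,Y,Y',\dots)=\phi(R(t,y,y',\dots))$, which proves the proposition.
\end{proof}

\section{Proof of the approximation theorem}\label{s:proofs}

\begin{proof}[Proof of Theorem {\rm\ref{t:main}}]
Assume first that $c(M,0)=1$, and use the coordinates and series of Theorem \ref{t:structure}. By \eqref{e:orbit}, both $w$ and $\tau$ are defining functions of $\O$ in $\M$, and they agree along $\mu_0$. Choose coordinates $(\xi,\tau)$ on $\M$ in which the curve $\mu_0$ is $\{\xi=0\}$. Then
\begin{equation}\label{e:wtau}
w=\tau\,\omega(\xi,\tau),\qquad \omega(0,\tau)=1,
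\end{equation}
with $\omega$ holomorphic.

Expand \eqref{e:identity} in powers of $(\xi,u,v)$. By \eqref{e:wtau} and the chain rule, each coefficient has the form $R_\alpha(\tau,y(\tau),y'(\tau),\dots)$, where $R_\alpha$ has components in $\D\otimes\C$. Since $y$ is real, it annihilates the real and imaginary parts of the $R_\alpha$. Apply Proposition \ref{p:ode} to $y(t)$ and to $y(-t)$. We obtain a holomorphic map $Y$ on a double sector $S_\varepsilon\cup-S_\varepsilon$ with expansion $y$. It satisfies $Y(\bar t)=\overline{Y(t)}$, and it solves each equation $R_\alpha=0$ for small real $t\neq0$.

By \eqref{e:wtau}, the function
\[
E(\xi,u,v,\tau)=\rho\big(\Psi(x,u,Y(w)),\bar\Psi(\tilde x,v,Y(\tau))\big)
\]
is holomorphic for $(\xi,u,v)$ in a polydisc and $\tau$ in a smaller double sector $S'$. Its Taylor coefficients at $(\xi,u,v)=0$ are the functions $R_\alpha(\tau,Y(\tau),Y'(\tau),\dots)$. They vanish on both components of $S'$ by the identity theorem. Therefore $E\equiv0$.

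On $M$ we have $w=\bar w\,\omega$, with $\omega$ close to $1$. So at every point of $M$ near $0$, either $w=0$ or both $w$ and $\bar w$ lie in $S'$. There is a $C^\infty$ map $\tilde Y$, defined near $0\in\C$, that equals $Y$ on $S'$ and has Taylor series $y(w)$ at $0$. To obtain it, take any smooth $Y_0$ with this Taylor series, and add to it the flat function $Y-Y_0$ multiplied by a cutoff function of $\arg w$.

Let $u^k$ be the Taylor polynomial of $\hat u$ of degree $k$, and put
\[
h^k(Z)=\Psi\big(x,u^k(Z),\tilde Y(w)\big),\qquad Z\in M .
\]
This map is smooth. It extends holomorphically near each point of the dense subset $M\setminus W$ of $M$, so it is CR. Its Taylor series $\Psi(x,u^k(Z),y(w))$ agrees with $H$ up to order $k$, by \eqref{e:param}. Finally, $E\equiv0$ gives $\rho(h^k,\overline{h^k})=0$ on $M\setminus W$, and hence on $M$.

Now assume that $c(M,0)=0$. The generic submanifold $M\times\R\subset\C^{N+1}$ has the orbit $M\times\{0\}$, of codimension one. Apply Theorem \ref{t:structure} to it, regarding $H$ as independent of the last variable. Here $W=\C^N\times\{0\}$, and $x$ restricts to coordinates on $W$. Setting $w=\tau=0$ gives
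\[
H=\Psi(x,\hat u(x,0),0),\qquad \rho\big(\Psi(x,u,0),\bar\Psi(\tilde x,v,0)\big)=0\ \text{ on }\M .
\]
The holomorphic map $\Psi(x,u^k(x,0),0)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{c:equiv}}]
If $H$ is a formal equivalence, the map $h^1$ has the same invertible linear part as $H$. It is therefore a CR diffeomorphism from $(M,0)$ onto $(M',0)$. Conversely, the Taylor series of a smooth CR diffeomorphism is a formal equivalence.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{t:exact}}]
For $c(M,0)=0$ this is the main theorem of \cite{Su}. Let $c(M,0)=1$ and put $\Phi(Z,u)=\Psi(x,u,y(w))$. It suffices to show that $\Phi$ does not depend on $u$, since the map $h^k$ above then has Taylor series $H$.

Suppose that it does. Let $X(Z)\ne0$ be the coefficient of a monomial of lowest degree in $u$ in $\Phi(Z,\hat u+u)-H(Z)$. Write $\M'$ as $\chi'^*=\bar Q'(\chi',Z')$, and split $H=(F,G)$ accordingly. Setting $v=\bar{\hat u}(\zeta)$ in \eqref{e:identity}, we get
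\[
\d_{Z'}\bar Q'\big(\bar F(\zeta),H(Z)\big)\,X(Z)=0\quad\text{on }\M .
\]
Since $\J H\not\equiv0$, the map $(H,\bar H):\M\to\M'$ has full generic rank. In coordinates it is $(Z,\chi)\mapsto(H(Z),\bar F(\zeta))$, so $\det\d_\chi\big(\bar F(\zeta)\big)\not\equiv0$. Repeated differentiation in $\chi$ now gives
\[
(\d_{Z'}\d_{\chi'}^\alpha\bar Q')\big(\bar F(\zeta),H(Z)\big)\,X(Z)=0\quad\text{for all }\alpha .
\]
Holomorphic nondegeneracy of $M'$ means that the matrix $(\d_{Z'}\d^\alpha_{\chi'}\bar Q')_\alpha$ has generic rank $N$ (Stanton's criterion, see \cite[\S11.3]{BER}). A nonzero minor remains nonzero after composition with a map of full generic rank. Thus $X=0$, a contradiction.
\end{proof}

\section{Orbits of codimension two}\label{s:example}

As in \cite{KS}, the obstruction is the monodromy of a linear differential equation. In codimension two the loop that carries it can be placed inside the manifold.

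\begin{proof}[Proof of Theorem {\rm\ref{t:example}}]
Euler's series $E(t)=\sum_{k\ge1}(k-1)!\,t^k$ solves
\begin{equation}\label{e:euler}
t^2E'=E-t .
\end{equation}
Put $w=\tau/(1-\sigma\tau)$, so that $\sigma=1/\tau-1/w$ and $\d_\sigma w=w^2$. Then $\d_\sigma(E(w))=E(w)-w$, and therefore
\begin{equation}\label{e:shift}
E(w)=e^\sigma E(\tau)-g(\sigma,\tau),\qquad g(\sigma,\tau)=\int_0^\sigma\frac{e^{\sigma-r}\,\tau}{1-r\tau}\,dr .
\end{equation}
The function $g$ is holomorphic near $0$. The same identity holds for every local holomorphic solution $E_*$ of \eqref{e:euler} on $\C\setminus\{0\}$.

For $\epsilon\in\{0,1\}$, let $\mathcal N_\epsilon$ be the germ of a complex hypersurface in the space of $(z,w,\chi,\tau)$ defined by
\[
w=\frac{\tau}{1-\sigma\tau},\qquad z=\chi e^\sigma+\sigma-\epsilon g(\sigma,\tau),
\]
where $\sigma$ is eliminated by means of the second equation. Put
\[
M_\epsilon=\{(z_1,w_1,z_2,w_2)\in\C^4:(z_1,w_1,\bar z_2,\bar w_2)\in\mathcal N_\epsilon\}.
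\]
Its tangent space at $0$ is $\{w_1=\bar w_2\}$, so $M_\epsilon$ is generic of codimension two. The orbit of $0$ is the complex plane $\Sigma=\{w_1=w_2=0\}$, which has codimension two in $M_\epsilon$. By \eqref{e:shift}, and because $E$ has real coefficients, the map $(z_j,w_j)\mapsto(z_j+E(w_j),w_j)$, $j=1,2$, is a formal equivalence from $M_0$ to $M_1$.

Off $\Sigma$, choose a local solution $E_*$ of \eqref{e:euler} and put
\begin{align*}
x&=e^{-1/w},& y&=z-\epsilon E_*(w)+1/w,\\
\alpha&=e^{1/\tau}\big(\chi-\epsilon E_*(\tau)\big),& \beta&=1/\tau .
\end{align*}
These are local coordinates, and by \eqref{e:shift} the equation of $\mathcal N_\epsilon$ becomes $y=\alpha x+\beta$. We thus obtain a possibly multivalued local CR diffeomorphism $D_\epsilon$ from $M_\epsilon\setminus\Sigma$ to the manifold of incident points and lines
\[
\mathcal F=\Big\{([p],[q])\in\P^2\times\P^2:\ \sum p_i\bar q_i=0\Big\}.
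\]
The map $D_0$ is single-valued. The map $D_1$ is not, since $E_*=-e^{-1/w}\int e^{1/w}\,dw/w$. Along the arbitrarily small loops $z=\chi=0$, $w=\tau=re^{i\theta}$, the coordinate $y$ changes into $y+2\pi ix$.

In suitable frames the Levi form of $\mathcal F$ is $(\xi_1,\xi_2)\mapsto\xi_1\bar\xi_2\in\C$. So $M_\epsilon\setminus\Sigma$ is minimal and Levi nondegenerate, while the Levi form vanishes on $\Sigma$.

Let $\mathcal G$ be the group of automorphisms of $\mathcal F$ generated by $\mathrm{PGL}_3(\C)$ and the exchange of $p$ and $q$. We recall why a local smooth CR diffeomorphism $\psi$ of $\mathcal F$ agrees locally with an element of $\mathcal G$. The null directions of the Levi form are tangent to the complex curves $\{p=\text{const}\}$ and $\{q=\text{const}\}$. So $\psi$ preserves or exchanges these two foliations, and we may assume that it preserves them. It then induces a local diffeomorphism of $\P^2$ that maps the lines of an open family holomorphically into lines. The differential of this map is complex linear on an open set of complex directions, so the map is holomorphic. It preserves the equation $y''=0$, so it is projective by Lie's classical theorem, and it determines $\psi$.

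Suppose now that $f:(M_0,0)\to(M_1,0)$ is a smooth CR diffeomorphism. It preserves $\Sigma$, the set where the Levi form vanishes. Locally off $\Sigma$, a branch of $D_1\circ f$ equals $\psi\circ D_0$ for some $\psi\in\mathcal G$. Two elements of $\mathcal G$ that agree on an open set are equal, so $\psi$ does not change under continuation along a path. As $D_0$ is single-valued, $D_1$ has trivial monodromy along all small loops in $M_1\setminus\Sigma$. This is a contradiction.
\end{proof}

\end{document}
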